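\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\HH}{\mathbb H}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\scalar}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

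\begin{document}
\title{Stacked Bubbles and the Multi-Bubble Problem\\ Beyond $n+1$ Bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sullivan's conjecture, recently proved, identifies the least-perimeter way to enclose and separate $N\le n+1$ volumes in $\R^n$ and $\S^n$. For larger $N$ there is no standard bubble. We describe the minimizers for \emph{every} $N$ and every $n\ge2$ on an open set of volumes: the first $n+1$ volumes are arbitrary, and each further one is small enough in terms of its predecessors. Every minimizer is then a \emph{stacked bubble}, obtained from a standard bubble by repeatedly replacing a vertex with a new cell. In particular, its interfaces are exactly spherical, its cells are connected, and it obeys Plateau's laws in all codimensions.

For $N=n+2$ and all volumes, we find the unique minimizer among clusters in which some two cells are not adjacent. It is the stacked bubble in which the two smallest cells do not touch. It is the global minimizer when one volume is small, which settles the five-bubble problem in $\R^3$ in that range.

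The main tool is a Schwarz lemma for the volumes of Möbius images of a cluster, proved here for models which are not conformally flat.
\end{abstract}

\section{Introduction}

Let $\M^n$ be $\R^n$ or the unit sphere $\S^n\subset\R^{n+1}$, with $n\ge2$, and put $m=n-1$. An \emph{$N$-bubble cluster} is a partition $\Omega=(\Omega_0,\dots,\Omega_N)$ of $\M^n$ into cells of positive volume and locally finite perimeter, in which $\Omega_1,\dots,\Omega_N$ have finite volume. Its interfaces and perimeter are
\[
\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j,\qquad P(\Omega)=\sum_{i<j}\mathcal H^{m}(\Sigma_{ij}).
\]
Two cells are \emph{adjacent} if their interface has positive measure. We write $I(v)$ for the least perimeter of a cluster with $|\Omega_i|=v_i$ for $1\le i\le N$, and call a cluster attaining it a \emph{minimizer}. Null sets are ignored, and $\R^n\cup\{\infty\}$ is identified with $\S^n$ by stereographic projection.

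Following Milman and Neeman \cite{MN-structure,MN-Plateau}, we call a cluster \emph{spherical Voronoi} if
\[
\Omega_i=\{x\in\S^n:\ c_i\cdot x+k_i<c_j\cdot x+k_j\ \text{ for all }j\ne i\},
\]
with $|c_i-c_j|^2=1+(k_i-k_j)^2$ for all adjacent pairs. It is a \emph{standard bubble} if all pairs are adjacent, which is possible only for $N\le n+1$. The following was conjectured by Sullivan \cite[Problem 2]{SM}.

\begin{theorem*}[Multi-Bubble Theorem \cite{Wang,Crit1,Crit2,LG}]
For $N\le n+1$ and all volumes, the standard bubble is the unique minimizer in $\R^n$ and in $\S^n$, up to isometry.
\end{theorem*}

This work concerns $N\ge n+2$. The combinatorial types we need are those of stacked polytopes.

\begin{definition*}[Stacking]
Start with a set of $n+2$ labels, called a \emph{simplex}. A \emph{facet} is a set of $n+1$ labels in a simplex, and it is \emph{free} if it lies in only one simplex. Repeatedly choose a free facet $S$ and a new label $a$, and declare $S\cup\{a\}$ a simplex. The resulting collection $\T$ is a \emph{stacking}, the facets used are its \emph{separators}, and the pairs contained in a simplex are its \emph{edges}.
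\end{definition*}

The simplices, joined along the separators, form a tree, and the construction may be started from any one of them. A separator $S$ splits the other labels into two \emph{sides}. Two labels which do not form an edge lie on opposite sides of some separator.

A \emph{stacked bubble} of type $\T$ is built in the same way. Start from a standard $(n+1)$-bubble. Repeatedly replace a neighborhood of a vertex (a point where $n+1$ cells meet) by a new cell, bounded by $n+1$ spheres which meet the old interfaces at $120^\circ$. The old interfaces do not move. See Definition \ref{def:stacked} for the precise version.

\subsection{Previously known and related results}

\begin{itemize}
\item \emph{Up to $n+1$ bubbles.} The double bubble theorem in $\R^3$ is due to Hutchings, Morgan, Ritoré and Ros \cite{HMRR}. Milman and Neeman \cite{MN-structure,MN-Plateau} proved that minimizers are spherical Voronoi for $N\le n$, and that standard bubbles minimize for $N\le\min(5,n)$. Wang \cite{Wang0} treated all $N\le n$. The full theorem was obtained in \cite{Wang,Crit1,Crit2} by following a cluster along its Möbius orbit. Lu, Wang, Wang, Xia and Zhang \cite{LG} recast the key step as a Schwarz lemma for harmonic maps.
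\item \emph{More bubbles.} Some equal-area cases are known in dimension two, such as four bubbles in the plane \cite{PT} and twelve cells on $\S^2$ \cite{Hales}. We know of no previously identified minimizer with $n\ge3$ and $N\ge n+2$.
\item \emph{Decoration.} Inserting a cell at a vertex of an equilibrium without moving the other walls is a classical construction for planar foams \cite{WH}. The issue here is minimality.
\end{itemize}

\subsection{Minimizers with arbitrarily many bubbles}

\begin{theorem}\label{thm:main}
Let $n\ge2$. For each $N\ge n+1$ there is a non-empty open set $\mathcal U_N$ of volume vectors $(v_1,\dots,v_N)$ for which every minimizer in $\M^n$ is a stacked bubble. The set $\mathcal U_{n+1}$ contains all volume vectors. If $v\in\mathcal U_N$, then $(v,v_{N+1})\in\mathcal U_{N+1}$ for all sufficiently small $v_{N+1}>0$.
\end{theorem}

These minimizers are thus spherical Voronoi, with connected cells and no empty chambers. They are locally standard bubbles, hence Plateau clusters in the sense of \cite{MN-Plateau}. Note that the conclusion is exact, and not merely asymptotic as the small volumes tend to zero.

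\subsection{The $(n+2)$-bubble problem}

A stacking of $n+3$ labels has one separator, and exactly one pair which is not an edge. The next result holds for all volumes.

\begin{theorem}\label{thm:n+2}
Let $n\ge2$ and $N=n+2$. For every volume vector there is a stacked bubble $\Omega^*$ in $\M^n$ with these volumes whose non-adjacent cells are the two smallest. If $\Omega$ has the same volumes and some two of its cells are not adjacent, then
\[
P(\Omega)\ge P(\Omega^*).
\]
Equality holds only if $\Omega=\Omega^*$, up to isometry and relabeling of cells of equal volume.
\end{theorem}

A spherical Voronoi cluster cannot have $n+3$ pairwise adjacent cells, since its vectors $c_i$ would be affinely independent in $\R^{n+1}$. Hence Theorems \ref{thm:main} and \ref{thm:n+2} give:

\begin{corollary}
A minimizing $(n+2)$-bubble cluster either is $\Omega^*$, or has all its cells pairwise adjacent and is not spherical Voronoi. Given any $v_1,\dots,v_{n+1}$, the first alternative holds for all sufficiently small $v_{n+2}$.
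\end{corollary}

\subsection{The challenge}

We use the Möbius orbit method of \cite{Wang,Crit1,Crit2}, and the Bochner formula of \cite{LG}. The models in those works are Möbius images of a single flat simplicial partition. A stacked bubble with long necks has no flat Möbius image, and this causes three difficulties.

First, the concavity needed in the Bochner formula no longer comes from translating a fixed cone. We derive it instead from Prékopa's theorem inside the unit ball. Second, stacked bubbles of a given type exist only for some volumes, so the entire orbit of a competitor has to be kept in that range. The following Möbius invariant condition does this. In it, $\delta_n>0$ is a small dimensional constant fixed in Lemma \ref{lem:range}.

\begin{definition*}[Necks]
A cluster \emph{has necks along $\T$} if for each separator $S$ it has a Möbius image in $\S^n$ with the following properties. The closures of the cells on the two sides of $S$ lie in two antipodal open caps of radius $\delta_n$, one side in each, and every cell in $S$ has volume greater than $|\S^n|/(2n+2)$.
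\end{definition*}

\begin{theorem}\label{thm:necks}
If a cluster in $\S^n$ has necks along $\T$, then there is a stacked bubble of type $\T$ with the same volumes and no larger perimeter. Equality of the perimeters forces the two to be isometric. A minimizer in $\R^n$ with necks along $\T$ is a stacked bubble of type $\T$.
\end{theorem}

Third, a small cell of a minimizer could a priori be scattered along the interfaces. We show that it sits at a single vertex by a barrier argument in hyperbolic space. This requires no regularity theory at the singular strata.

\section{Stacked bubbles}

We write $a_{ij}=a_i-a_j$, and $\bar a_S$ for the average of the $a_i$ over $i\in S$.

\subsection{Sites and viewpoints}

Equip $\R^{n+1,1}$ with $\scalar{(x,s),(y,t)}=x\cdot y-st$. Let $\HH$ be the upper unit hyperboloid, with origin $o=(0,1)$. The closed unit ball $\B\subset\R^{n+1}$ is its compactified Klein model. For $z\in\HH$ at distance $r$ from $o$ in the direction $\theta$, put
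\[
\rho_z(x)=-\scalar{z,(x,1)}^{-1}=(\cosh r-\sinh r\ \theta\cdot x)^{-1},\qquad x\in\S^n .
\]
Measuring a cluster with the conformal factor $\rho_z$ amounts to applying a Möbius map which takes $z$ to $o$. The volumes and perimeter \emph{seen from $z$} are
\[
v_i(z)=\int_{\Omega_i}\rho_z^n,\qquad A(z)=\sum_{i<j}A_{ij}(z),\qquad A_{ij}(z)=\int_{\Sigma_{ij}}\rho_z^{m}.
\]
Since $|\nabla\rho|=\rho$ and $\Delta\rho^p=p(p-n)\rho^p$ on $\HH$, we have
\begin{equation}\label{eq:harmonic}
\Delta v_i=0,\qquad |\nabla v_i|\le nv_i,\qquad(\Delta+m)A_{ij}=0 .
\end{equation}
The Euclidean metric is a limit of these. Let $z_s$ be the point $(0,s)$ of the upper half-space model. It lies at distance $\log s$ from $o$, and $2z_s/s$ converges to a null vector $\xi$ over $\infty$. The conformal factor is $2s/(s^2+|y|^2)$ on $\R^n$, so for a cluster in $\R^n$
\begin{equation}\label{eq:flat}
(s/2)^nv_i(z_s)\to|\Omega_i|\quad(i\ge1),\qquad (s/2)^mA(z_s)\to P(\Omega)\qquad(s\to\infty).
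\end{equation}

Given \emph{sites} $Y_i=(c_i,-k_i)$, put $\varphi_i(x)=\scalar{Y_i,(x,1)}=c_i\cdot x+k_i$. For a set $J$ of labels, let $\Omega^J$ be the partition of $\S^n$ according to which $\varphi_i$, $i\in J$, is smallest. It is a standard bubble if $\scalar{Y_{ij},Y_{ij}}=1$ for all distinct $i,j\in J$. The \emph{pressures} seen from $z$ are $\scalar{Y_i,z}$, and the Euclidean pressures are $\scalar{Y_i,\xi}$. They are defined up to a common constant. If $\scalar{Y_{ij},Y_{ij}}=1$, then cell $i$ lies in a ball of boundary curvature $k_{ij}$. So in either space
\begin{equation}\label{eq:cap}
k_{ij}\le(b_n/|\Omega_i|)^{1/n},\qquad b_n=\text{the volume of the unit ball of }\R^n .
\end{equation}

\subsection{Definition and structure}

Fix a stacking $\T$, and sites with $\scalar{Y_{ij},Y_{ij}}=1$ on all edges. Each simplex $K$ has a \emph{center} $o_K\in\HH$, the point orthogonal to all $Y_{ij}$ with $i,j\in K$. Let $S$ separate $K=S\cup\{b\}$ from $K'=S\cup\{a\}$. The orthogonal complement of $\{Y_{ij}\}_{i,j\in S}$ is a Lorentzian plane, which meets $\HH$ in a geodesic $\gamma_S$. It contains unit spacelike vectors $\nu_a,\nu_b$ with
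\[
Y_a-\bar Y_S=h\nu_a,\qquad Y_b-\bar Y_S=h\nu_b,\qquad h^2=\tfrac{n+2}{2n+2}.
\]
The sites are \emph{unfolded} at $S$ if $\nu_a$ and $\nu_b$ lie on different branches of the unit hyperbola. We can then parametrize $\gamma_S$ by arclength so that
\[
\scalar{\nu_a,\gamma_S(t)}=\sinh(t_a-t),\qquad\scalar{\nu_b,\gamma_S(t)}=\sinh(t-t_b).
\]
Thus $o_{K'}=\gamma_S(t_a)$ and $o_K=\gamma_S(t_b)$. We call $\ell_S=t_a-t_b$ the \emph{neck length}.

\begin{definition}\label{def:stacked}
A \emph{stacked bubble of type $\T$} is the partition defined by sites as above which are unfolded with $\ell_S\ge2$ at every separator. If there is only one separator, we require only $\ell_S>0$. In $\R^n$ we also require $\infty\in\Omega_0$.
\end{definition}

\begin{lemma}\label{lem:structure}
Let $\Omega$ be a stacked bubble.
\begin{enumerate}[(i)]
\item With $K$ running over the simplices and $S$ over the separators,
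\begin{equation}\label{eq:IE}
\min_i\varphi_i=\sum_K\min_{i\in K}\varphi_i-\sum_S\min_{i\in S}\varphi_i\ \text{ on }\B,\qquad
1_{\Omega_i}=\sum_{K\ni i}1_{\Omega_i^K}-\sum_{S\ni i}1_{\Omega^S_i}.
\end{equation}
Similarly $P(\Omega)=\sum_KP(\Omega^K)-\sum_SP(\Omega^S)$. The first identity persists under small changes of the $k_i$.
\item Near each point, $\Omega$ coincides with some $\Omega^K$. At most $n+1$ cells meet at a point, and the points where $n+1$ meet correspond to the free facets.
\item The cells are connected, and the adjacent pairs are exactly the edges.
\end{enumerate}
\end{lemma}

\begin{proof}
For neighboring simplices, let $H_{K\to K'}\subset\B$ be the closed half-space containing $o_{K'}$ which is bounded by the bisector of $[o_K,o_{K'}]$. Seen from $o_K$, it subtends a cap of radius $\arccos\tanh(\ell_S/2)$. This is less than $\pi/4$ when $\ell_S\ge2$. The geodesics from $o_K$ to its neighbors point towards vertices of a regular simplex, and so make obtuse angles. Hence the half-spaces attached to $K$ are pairwise disjoint, which is automatic if there is one separator. It follows that the half-spaces are nested along directed paths of the tree. Let $D_K$ be the closure of the complement of those attached to $K$. The sets $D_K$ cover $\B$.

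Let $x\in D_K$, and let $K''\to K'=S\cup\{a\}$ point away from $K$. The set $\{\varphi_a\le\bar\varphi_S\}$ is the half-space perpendicular to $\gamma_S$ at $o_{K'}$, facing away from $o_{K''}$. It lies in the interior of $H_{K''\to K'}$, so it misses $x$. Therefore $\varphi_a(x)>\min_S\varphi(x)$. Near $D_K$, then, the terms $K'$ and $S$ in \eqref{eq:IE} cancel, and the minimum is attained only in $K$. This gives (i) and (ii).

Seen from $o_K$, the cells of $\Omega^K$ are spherical simplices. Intersecting with $D_K$ removes disjoint caps centered at some of their vertices. This leaves every cell connected and every interface non-empty. The pieces of cell $i$ are glued along the subtree of simplices containing $i$, which proves (iii).
\end{proof}

We record a consequence of the second identity in \eqref{eq:IE} alone. If $\A$ is the side of $S$ containing $a$, and $K'=S\cup\{a\}$, then
\begin{equation}\label{eq:side}
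\textstyle\bigcup_{i\in\A}\Omega_i\supset\Omega_a^{K'} .
\end{equation}
Indeed, sum the identity over $i\in\A$. The simplex $K'$ contributes $1_{\Omega_a^{K'}}$. Each simplex beyond it, paired with its separator, contributes a non-negative function, because its new label is in $\A$.

\subsection{Prescribing the pressures}

The function $\nu\mapsto\scalar{\nu,o}$ maps each branch of the hyperbola bijectively onto $\R$. So, simplex by simplex, every pressure vector $k$ is realized by unfolded sites, uniquely up to isometry. The projection of $o$ to the plane of $\gamma_S$ has length $\varrho$, where $\varrho^2=1+2\sum_{i\in S}(k_i-\bar k_S)^2$. With $\alpha=(k_a-\bar k_S)/h$ and $\beta=(k_b-\bar k_S)/h$, we get
\begin{equation}\label{eq:ell}
\ell_S=\operatorname{arsinh}(\alpha/\varrho)+\operatorname{arsinh}(\beta/\varrho).
\end{equation}
Thus $\ell_S>0$ if and only if $k_a+k_b>2\bar k_S$, and $\ell_S>2$ if and only if
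\begin{equation}\label{eq:convex}
\alpha+\beta>\sqrt{4\varrho^2\sinh^21+(\alpha-\beta)^2\tanh^21}\,.
\end{equation}
The right-hand side is convex in $k$. Hence $\K_\T=\{k:\ell_S>2\text{ for all }S\}$ is open and \emph{convex}.

\section{The model profile}

In Sections 3--5, volume vectors $v=(v_0,\dots,v_N)$ have sum $|\S^n|$. We write $e_{ij}=e_i-e_j$, and invert matrices on $\mathbf 1^\perp$.

\subsection{Two families of models}

Let $\tau$ be the Student measure on $\R^d$, with density proportional to $(1+|x|^2)^{-(n+d)/2}$ and total mass $|\S^n|$. Its marginals are again of this form. For points $y_i\in\R^d$, put
\begin{equation}\label{eq:E}
\E(k)=\int\max_i(y_i\cdot x-k_i)\,d\tau(x).
\end{equation}
We write $\E_J$ when the $y_i$, $i\in J$, are the vertices of a regular simplex with unit edges. A \emph{model} is one of the following.
\begin{itemize}
\item \emph{Simplicial:} $\E$ is given by \eqref{eq:E} with affinely independent $y_i$. All pairs are edges, $G_0$ is the Gram matrix of the $y_i$, and $\K=\R^{N+1}$.
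\item \emph{Stacked:} $\E=\sum_K\E_K-\sum_S\E_S$ for a stacking $\T$, with $G_0=\frac12\Id$ and $\K=\K_\T$.
\end{itemize}
In both cases $\E$ is smooth. Put
\[
V=-\nabla\E,\qquad F=\nabla^2\E=\sum_{i<j}w_{ij}\,e_{ij}\otimes e_{ij},\qquad G=G_0+k\otimes k ,
\]
where $w_{ij}=0$ unless $ij$ is an edge. We first claim that
\begin{equation}\label{eq:PDE}
\tr(FG)=m\,(\E+k\cdot V).
\end{equation}
By linearity it suffices to treat \eqref{eq:E}. Up to its mass, $\tau$ is the law of $g/\chi$, with $g$ standard Gaussian and $\chi$ an independent $\chi_n$ variable. The Gaussian analogue $\mathcal G$ of $\E$ satisfies $\tr(G_0\nabla^2\mathcal G)=\mathcal G-k\cdot\nabla\mathcal G$. Let $f(t)$ be the value of this function at $tk$. Then the two sides of \eqref{eq:PDE} are $|\S^n|$ times $\mathbb E[\chi f(\chi)-f'(\chi)]$ and $m\,\mathbb E[f(\chi)/\chi]$. These agree by integration by parts.

For $|J|\le n+2$, the standard bubble with pressures $k$ has volumes $-\nabla\E_J(k)$ \cite[Lemma 2.4]{LG} and perimeter $\tr(FG)$ \cite[Proposition 7.25 and its proof]{MN-Plateau}. By Lemma \ref{lem:structure}, a stacked bubble with pressures $k$ therefore has volumes $V(k)$ and perimeter $\tr(FG)$.

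The next lemma shows that $F>0$ on $\mathbf1^\perp$ throughout $\overline\K$. Since $\K$ is convex, $V$ is a diffeomorphism from $\K$ (modulo constants) onto an open set $\mathcal V$. On $\mathcal V$ we define the \emph{model profile}
\begin{equation}\label{eq:profile}
\I(v)=m\min_{k\in\K}\big(k\cdot v+\E(k)\big).
\end{equation}
At $v=V(k)$ it satisfies $\I=\tr(FG)$ and $\nabla^2\I=-mF^{-1}$. For a simplicial model, $\mathcal V$ consists of all positive volume vectors. We write $\I_J$ for the profile of $\E_J$, with $\I_J=0$ when $|J|=1$.

\subsection{Concavity of the interface weights}

\begin{lemma}\label{lem:facet}
Let $k$ be arbitrary for a simplicial model, or the pressure vector of a stacked bubble. For each edge $ij$ we have $w_{ij}>0$. For $l\ne i,j$, the derivative $\partial_lw_{ij}$ is positive if $ijl$ is a triangle of edges, and zero otherwise. Moreover, for all $b$,
\begin{equation}\label{eq:facet}
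\nabla^2w_{ij}[b,b]\le\frac{n+2}{n+1}\,\frac{(\nabla w_{ij}\cdot b)^2}{w_{ij}}-\gamma_{ij}\,b_{ij}^2,
\end{equation}
where $\gamma_{ij}\ge0$, and $\gamma_{ij}>0$ in the stacked case.
\end{lemma}

\begin{proof}
In the simplicial case take $d=N$. Then $|y_{ij}|w_{ij}$ is the integral of the density of $\tau$ over a $(d-1)$-dimensional convex cone, which is translated as $k$ varies. The sign assertions are clear. The density to the power $-1/(n+d)$ is convex, so $w_{ij}^{-1/(n+1)}$ is convex by the Borell--Brascamp--Lieb inequality \cite{Borell,BL}. This is \eqref{eq:facet}.

In the stacked case, let $\omega_p=(1-|x|^2)_+^p/(2^pp!)$ on $\R^{n+1}$ for $p\ge0$, and let $\omega_{-1}$ be the surface measure of $\S^n$. Keeping the vectors $c_i$ of the stacked bubble \emph{fixed}, define
\[
\Phi_p(\kappa)=-\int\min_i(c_i\cdot x+\kappa_i)\,\omega_p .
\]
We claim that
\begin{equation}\label{eq:shift}
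\nabla^{p+2}\E(k)=n(n+1)\cdots(n+p)\,\nabla^{p+2}\Phi_p(k),\qquad p\ge0 .
\end{equation}
By \eqref{eq:IE}, it is enough to prove this for a single simplex or separator. There $\Phi_p$ depends only on $\kappa$ and on the Gram matrix $\Gamma$ of the $c_i$. It is smooth where $\Gamma-\kappa\otimes\kappa>0$ on $\mathbf1^\perp$, as one sees in polar coordinates about a common point of the cells inside the ball. Now $\nabla\omega_{p+1}=-x\,\omega_p$, and the minimum is homogeneous. Integrating by parts gives
\[
\partial_\Gamma\Phi_p=\tfrac12\nabla^2\Phi_{p+1},\qquad \Phi_p+\kappa\cdot\nabla\Phi_{p+1}=(n+2p+4)\,\Phi_{p+1}.
\]
So the total derivative in $k$ of $\nabla^{p+2}\Phi_p$, along $\kappa=k$ and $\Gamma=G_0+k\otimes k$, is
\[
\nabla^{p+3}\Phi_p+k\cdot\nabla^{p+4}\Phi_{p+1}=(n+p+1)\,\nabla^{p+3}\Phi_{p+1}.
\]
Starting from $\nabla\E=-V=\nabla\Phi_{-1}$, we obtain \eqref{eq:shift} by induction.

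Fix an edge $ij$. Let $Q(\kappa)$ be the convex polyhedron on which $i$ and $j$ both attain the minimum. The coefficient of $e_{ij}\otimes e_{ij}$ in $\nabla^2\Phi_p$ is $\Theta_p(\kappa)=|c_{ij}|^{-1}\int_{Q(\kappa)}\omega_p$. By \eqref{eq:shift},
\begin{equation}\label{eq:wTheta}
w_{ij}=n\Theta_0,\qquad\nabla w_{ij}=n(n+1)\nabla\Theta_1,\qquad\nabla^2w_{ij}=n(n+1)(n+2)\nabla^2\Theta_2 .
\end{equation}
The sign assertions follow, since near each center $o_K$ the partition of $\B$ is a simplicial cone. Next consider
\[
\Theta(\kappa,t)=\frac1{8|c_{ij}|}\int_{Q(\kappa)}(1+2t-|x|^2)_+^2 .
\]
At $t=0$ we have $\Theta=\Theta_2$, $\partial_t\Theta=\Theta_1$ and $\partial_t^2\Theta=\Theta_0$. Write the points of $Q(\kappa)$ as $x'-\kappa_{ij}c_{ij}/|c_{ij}|^2$ with $x'\perp c_{ij}$. The constraints defining $Q(\kappa)$ are linear in $(x',\kappa)$. By Prékopa's theorem \cite{Prekopa},
\[
\Theta(\kappa,t)=\Xi\big(\kappa,\ t-\kappa_{ij}^2/(2|c_{ij}|^2)\big)
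\]
with $\Xi$ log-concave. Given $b$, choose $s$ so that $\Theta$ has zero derivative in the direction $(b,s)$. Its second derivative in that direction then satisfies
\[
\nabla^2\Theta_2[b,b]+2s\,\nabla\Theta_1\cdot b+s^2\Theta_0\le-\Theta_1b_{ij}^2/|c_{ij}|^2 .
\]
The left-hand side is at least $\nabla^2\Theta_2[b,b]-(\nabla\Theta_1\cdot b)^2/\Theta_0$. With \eqref{eq:wTheta}, this gives \eqref{eq:facet}.
\end{proof}

\subsection{Small cells}

\begin{lemma}\label{lem:merge}
Let $J$ be a non-empty set of labels. Assume that it lies in a simplex (stacked model), or that its points $y_i$ are at mutual distance one (simplicial model). Let $v\in\mathcal V$, and obtain $\bar v$ by distributing the volume $t=\sum_{l\notin J}v_l$ among the cells of $J$ in any way. Then $\I(v)\le\I_J(\bar v)+Ct^{m/n}$, where $C$ depends only on the model.
\end{lemma}

\begin{proof}
We choose a test vector $k$ in \eqref{eq:profile}. Let $\lambda=(|\S^n|/t)^{1/n}\ge1$. On $J$, take the optimal pressures for $\I_J(\bar v)$, normalized to have minimum $0$, and truncate them at $\lambda$. Give pressure $\lambda$ to the other labels of a simplex containing $J$ (to all other labels, in the simplicial case). Build the stacking from this simplex, and give the $p$-th new label the pressure $L^p\lambda$. For large $L$, \eqref{eq:convex} shows that $k\in\K$.

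We have $\int(y\cdot x-\lambda)_+d\tau\le C\lambda^{-m}$ for each fixed $y$. So the truncation, and the addition of each label, increase $\E$ by at most $C\lambda^{-m}$. The term $k\cdot v$ increases by at most $C\lambda t$. Both quantities are $O(t^{m/n})$.
\end{proof}

\begin{lemma}\label{lem:insert}
There are constants $nb_n^{1/n}=\beta_1>\beta_2>\dots>\beta_{n+1}>0$ with the following property. Let $|J|\le n+1$ and $a\notin J$, and obtain $\bar v$ by distributing $v_a$ among the cells of $J$. Then, as $v_a/\min_{i\in J}v_i\to0$,
\[
\I_{J\cup\{a\}}(v)-\I_J(\bar v)=(\beta_{|J|}+o(1))\,v_a^{m/n}.
\]
\end{lemma}

\begin{proof}
Put $Z=y_a\cdot x-\max_{i\in J}y_i\cdot x$ and $g(\lambda)=\int(Z-\lambda)_+d\tau$. By scaling, $\lambda^mg(\lambda)$ has a positive limit as $\lambda\to\infty$. This limit decreases strictly when a vertex is added to $J$, because $Z$ decreases. Hence $m\min_\lambda(\lambda t+g(\lambda))\sim\beta_{|J|}t^{m/n}$ as $t\to0$, with $\beta_{|J|}$ as stated.

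By \eqref{eq:cap}, the optimal pressures of both profiles oscillate on $J$ by at most $\sigma=C(\min_Jv_i)^{-1/n}$. For such $k$, the difference $\E_{J\cup\{a\}}-\E_J$ lies between the two values $g(\lambda\pm\sigma)$, where $\lambda$ is $k_a$ minus any weighted average of the pressures on $J$. Minimizing over $k_a$ gives the claim with an error $O(\sigma v_a)=o(v_a^{m/n})$.
\end{proof}

\section{A Schwarz lemma for stacked bubbles}

For a symmetric matrix $B$, let $\E^{(3)}[B]$ and $\E^{(4)}[B,B]$ be the contractions of the third and fourth derivatives of $\E$ with one and two copies of $B$. Put $|\eta|_F^2=\eta\cdot F\eta$. The removal of circulations in the next proof adapts an idea of Wang \cite{Wang}.

\begin{lemma}\label{lem:quadratic}
Let $k$ be as in Lemma \ref{lem:facet}, and $F\eta=\E^{(3)}[B]$. Then
\[
\E^{(4)}[B,B]\le\frac{n+2}{n+1}|\eta|_F^2-\sum_{\text{edges}}\gamma_{ij}\,B(e_{ij},e_{ij})^2 .
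\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be antisymmetric, and put $b^{ij}=(B+\Lambda)^Te_{ij}$ and $f_{ij}=\nabla w_{ij}\cdot b^{ij}$. The derivatives of $\E$ are totally symmetric, so $\Lambda$ drops out of the following sums over edges:
\[
\sum\nabla^2w_{ij}[b^{ij},b^{ij}]=\E^{(4)}[B,B],\qquad\sum f_{ij}\,e_{ij}=\E^{(3)}[B].
\]
Thus $f$ is a flow with the same divergence as the flow $w_{ij}\eta_{ij}$. The contribution of $\Lambda$ to $f_{ij}$ is
\[
-\sum_{l\ne i,j}\partial_lw_{ij}\,(\Lambda_{ij}+\Lambda_{jl}+\Lambda_{li}).
\]
The weight $\partial_lw_{ij}=-\partial_{ijl}\E$ is symmetric in $i,j,l$, and is positive exactly on the triangles. So this is a weighted Laplacian on $1$-cochains, whose image is the span of the boundaries of the triangles. These boundaries span all cycles, both in a complete graph and, by induction, in the graph of a stacking. We may therefore choose $\Lambda$ so that $f_{ij}=w_{ij}\eta_{ij}$. Now sum \eqref{eq:facet}, noting that $b^{ij}\cdot e_{ij}=B(e_{ij},e_{ij})$.
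\end{proof}

Let $\Omega$ be any cluster in $\S^n$. Suppose that $v(z)=V(k(z))$ on an open subset of $\HH$, where $k(z)$ is smooth, is as in Lemma \ref{lem:facet}, and is normalized by $\sum k_i=0$. Define
\[
M_{ab}=\nabla k_a\cdot\nabla k_b,\qquad B=M-G,\qquad e=\tr(FM),\qquad u=\tr(FB)=e-\I .
\]
Since $v$ is harmonic and $\nabla v=-F\nabla k$,
\begin{equation}\label{eq:LI}
(\Delta+m)\,\I(v)=-me+m\I=-mu .
\end{equation}

\begin{lemma}[Bochner inequality]\label{lem:Bochner}
Let $F\eta=\E^{(3)}[B]$ with $\sum\eta_i=0$, and let $\nabla_0^2$ denote the traceless Hessian. Then $\Delta k=(n+1)k-\eta$, and
\[
\Delta u-(n+1)u\ge2|\nabla_0^2k|_F^2+\frac1{n+1}|\eta|_F^2+\sum_{\text{edges}}\gamma_{ij}B(e_{ij},e_{ij})^2 .
\]
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:PDE} once and twice gives
\[
\E^{(3)}[G]=-(n+1)Fk,\qquad\E^{(4)}[G,\cdot]=-(n+1)F-(n+3)\,k\cdot\nabla F .
\]
The equation $\Delta v=0$ reads $F\Delta k=-\E^{(3)}[M]$, which gives the formula for $\Delta k$. Expanding $M=G+B$, we also get
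\[
\E^{(4)}[M,M]=-(n+1)\I-2(n+1)u+\tfrac{n+3}{n+1}\big(|\Delta k|_F^2-|\eta|_F^2\big)+\E^{(4)}[B,B].
\]
Apply Bochner's formula to $e=-\sum_a\nabla v_a\cdot\nabla k_a$, with $\mathrm{Ric}=-n$. This gives
\[
\Delta e=-2ne-2\sum_a\nabla^2v_a\cdot\nabla^2k_a-\sum_a\nabla v_a\cdot\nabla\Delta k_a .
\]
Substitute the derivatives of $\nabla v=-F\nabla k$ and of $F\Delta k=-\E^{(3)}[M]$. The two terms containing both $\E^{(3)}$ and $\nabla^2k$ cancel, leaving
\[
\Delta e=-2ne+2|\nabla^2k|_F^2+|\Delta k|_F^2-\E^{(4)}[M,M].
\]
Finally, $|\nabla^2k|_F^2=|\nabla^2_0k|_F^2+|\Delta k|_F^2/(n+1)$ and $\Delta u=\Delta e+me$. Hence
\[
\Delta u-(n+1)u=2|\nabla_0^2k|_F^2+\tfrac{n+3}{n+1}|\eta|_F^2-\E^{(4)}[B,B],
\]
and Lemma \ref{lem:quadratic} applies.
\end{proof}

\begin{proposition}[Schwarz lemma]\label{prop:Schwarz}
If $v(z)\in\mathcal V$ for all $z\in\HH$, then $u\le0$. That is, $(\Delta+m)\I(v)\ge0$.
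\end{proposition}

\begin{proof}
It suffices to show that $e$ is bounded. Indeed, $\Delta\cosh r=(n+1)\cosh r$, so the maximum principle and Lemma \ref{lem:Bochner} then give $u\le\eps\cosh r$ for every $\eps>0$.

By \eqref{eq:harmonic}, $|\nabla(\psi\cdot v)|\le n\min_c\sum_i|\psi_i-c|v_i$ for every vector $\psi$. So it is enough to bound this minimum by $C|\psi|_F$.

In the stacked case, regard $\psi$ as a piecewise constant function on the ball, partitioned by the sites of the model. By \eqref{eq:wTheta}, its total variation is $\frac1n\sum w_{ij}|c_{ij}||\psi_{ij}|$. By Cauchy--Schwarz this is at most $\frac1n|\psi|_F\sqrt{\I}$. The trace inequality for $BV$ functions on the ball gives the bound, since $\I$ is bounded.

In the simplicial case, let $j$ have the least pressure, and put $\lambda_i=1+k_{ij}$. Then $v_i\le C\lambda_i^{-n}$. Also, the facet between $i$ and $j$ contains a $(d-1)$-dimensional box of size comparable to $\lambda_i$, within distance $C\lambda_i$ of the origin. So $w_{ij}\ge c\lambda_i^{-n-1}$, and Cauchy--Schwarz gives $\sum_i|\psi_{ij}|v_i\le C|\psi|_F$.
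\end{proof}

\begin{lemma}[Rigidity]\label{lem:rigid}
Suppose that on some ball in $\HH$ the vectors $k(z)$ are pressures of stacked bubbles of type $\T$, and $u=0$. Then $\Omega$ is a stacked bubble of type $\T$, whose pressures seen from a point $z$ of this ball are $k(z)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Bochner}, $\nabla^2k_i$ is $k_i$ times the metric, so $k_i=\scalar{Y_i,z}$ for some sites $Y_i$. The same lemma gives $\scalar{Y_{ij},Y_{ij}}=|\nabla k_{ij}|^2-k_{ij}^2=1$ on the edges. Therefore $v(z)=V(k(z))$ is the alternating sum of the volumes of the standard bubbles $\Omega^K$ and $\Omega^S$, seen from $z$. Both expressions are harmonic, so they agree on all of $\HH$. Their boundary values give the second identity in \eqref{eq:IE}.

By \eqref{eq:side}, the cells $\Omega_a^{K'}$ and $\Omega_b^K$ at a separator are then disjoint. If the sites were not unfolded there, both cells would contain the same endpoint of $\gamma_S$. So the sites are unfolded, and they are those of the stacked bubble with pressures $k(z)$. By \eqref{eq:IE}, this bubble is $\Omega$.
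\end{proof}

\section{Perimeter comparison}

Let $\phi(r)$ be the mean of $\rho_z^m(x)$ over the sphere $d(o,z)=r$. It is a positive radial solution of $(\Delta+m)\phi=0$. We have $e^{mr}\phi(r)\to\infty$, because $\int_0^1t^{-m}dt=\infty$. Consequently $\rho_z^m(x)/\phi(r)$ is an approximate identity on $\S^n$ as $r\to\infty$.

By a \emph{supersolution} we mean a continuous function with $(\Delta+m)f\le0$ as distributions. Dividing by $\phi$ removes the zeroth-order term, and yields two facts.
\begin{enumerate}[(M1)]
\item A supersolution on an open set, non-negative on its boundary and at least $-o(\phi)$ at infinity, is non-negative.
\item A non-negative supersolution on $\HH$ either vanishes identically or is at least $ce^{-mr}$ for some $c>0$.
\end{enumerate}
For (M2), use the strong minimum principle, and then apply (M1) outside the unit ball. The function $(\cosh r-1)^{-m}$ is a subsolution there.

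\begin{proposition}\label{prop:compare}
Let $\Omega$ be a cluster of finite perimeter in $\S^n$, with $v(z)\in\mathcal V$ for all $z$. Suppose that every adjacent pair is an edge of the model, with $|y_{ij}|=1$ in the simplicial case. Then $D(z)=A(z)-\I(v(z))$ is a non-negative supersolution.
\end{proposition}

\begin{proof}
By \eqref{eq:harmonic} and Proposition \ref{prop:Schwarz}, $D$ is a supersolution. So its spherical mean, divided by $\phi$, is non-increasing in $r$. Since the origin is arbitrary, it suffices to show that this ratio has a non-negative limit.

Fix $z$. Let $A_{ij}(z)$ be the largest term of $A(z)$, and let $R$ be the sum of the others. Seen from $z$, every cell other than $i,j$ has perimeter at most $R$. We use the classical isoperimetric inequality on $\S^n$. If one of these cells fills at least half the sphere, its complement has volume at most $CR^{n/m}$, and Lemma \ref{lem:merge} with $|J|=1$ gives $\I\le CR$. Otherwise each of them has volume at most $CR^{n/m}$. Lemma \ref{lem:merge} with $J=\{i,j\}$ then bounds $\I$ by $CR$ plus the perimeter of a cap of volume $v_i$, hence by $A+CR$. In both cases
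\[
D\ge-CR\ge-C\sum\min(A_\alpha,A_{\alpha'}),
\]
the sum being over pairs of distinct interfaces.

The area measures $\mu_\alpha,\mu_{\alpha'}$ of distinct interfaces are mutually singular. Choose a continuous $\chi:\S^n\to[0,1]$ with $\int\chi\,d\mu_\alpha+\int(1-\chi)\,d\mu_{\alpha'}<\eps$. Bound the minimum by $\chi(\theta)A_\alpha+(1-\chi(\theta))A_{\alpha'}$, where $\theta$ is the direction of $z$. By the approximate identity property, its spherical mean is at most $(\eps+o(1))\phi$.
\end{proof}

\begin{lemma}\label{lem:range}
There is $\delta_n>0$ such that every cluster with necks along $\T$ has $v(z)\in\mathcal V=V(\K_\T)$ for all $z\in\HH$.
\end{lemma}

\begin{proof}
For a separator $S$ with sides $\A,\A'$, write $v(\A)=\sum_{i\in\A}v_i$ and consider the condition
\begin{equation}\label{eq:N}
\min\big(v(\A),v(\A')\big)<c_n\min_{i\in S}v_i .
\end{equation}

\emph{Step 1: for small $c_n\le1$, \eqref{eq:N} fails for every stacked bubble with $\ell_S=2$.} Up to a Möbius map, $\Omega^{K\cup K'}$ is then one fixed cluster. Let $z$ be the viewpoint which undoes this map, at distance $r$ in the direction $\theta$. Since $\rho_z\ge e^{-r}$, \eqref{eq:side} gives $v(\A),v(\A')\ge ce^{-nr}$. No point lies in all the closed cells $i\in S$ of $\Omega^{K\cup K'}$. So one of them is at a definite distance from $\theta$, and $v_i\le Ce^{-nr}$ for that cell.

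\emph{Step 2: if \eqref{eq:N} holds for all $S$, then $v\in\mathcal V$.} Orient each edge of the tree towards a side attaining the minimum. Suppose that two edges pointed into a simplex $K$, through $K\setminus\{b\}$ and $K\setminus\{b'\}$. Then $v_b<v_{b'}<v_b$, which is absurd. So all edges point away from a root simplex.

The volume vectors satisfying \eqref{eq:N} with this orientation form a convex set. It meets $\mathcal V$: build a stacked bubble from the root, with each new cell much smaller than the earlier ones. It misses $V(\partial\K_\T)$ by Step 1. Also $\mathcal V$ is open, and $V(\overline{\K_\T})$ is relatively closed among positive volume vectors by \eqref{eq:cap}. Hence the convex set lies in $\mathcal V$.

\emph{Step 3: necks imply \eqref{eq:N} from every viewpoint.} Pass to the Möbius image in the definition of necks. The direction $\theta$ of $z$ makes an angle of at least $\pi/2$ with the center of one of the two caps. If $\delta_n\le\pi/6$, then $\rho_z\le4e^{-r}$ on that cap. So that side has volume at most $C\delta_n^ne^{-nr}$, whereas $v_i(z)\ge ce^{-nr}$ for $i\in S$. Take $\delta_n$ small.
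\end{proof}

In the stacked model, $\I(v(z))$ is the perimeter of an actual cluster in $\S^n$ with volumes $v(z)$. For a cluster $\Omega$ in $\R^n$ with necks and with volumes $w$, it follows that
\begin{equation}\label{eq:liminf}
\liminf_{s\to\infty}\,(s/2)^m\,\I(v(z_s))\ge I(w),
\end{equation}
where $I$ is the Euclidean profile. To see this, cut the model's bubbles along a randomly rotated fixed triangulation of $\S^n$ with small mesh. The expected added area is $O(s^{-n})$. Map the pieces disjointly into $\R^n$ by almost isometric charts, and use \eqref{eq:flat} and the continuity of $I$.

\begin{proof}[Proof of Theorem \ref{thm:necks}]
Cells on opposite sides of a separator are not adjacent, so every adjacent pair is an edge. By Lemma \ref{lem:range}, Proposition \ref{prop:compare} applies. On $\S^n$, the asserted inequality is $D(o)\ge0$. If equality holds, then $D\equiv0$ by (M2). For a minimizer in $\R^n$, \eqref{eq:flat} and \eqref{eq:liminf} give $s^mD(z_s)\to0$, so again $D\equiv0$. In both cases $u\equiv0$ by \eqref{eq:LI}, and Lemma \ref{lem:rigid} concludes the proof.
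\end{proof}

\section{The $(n+2)$-bubble problem}

We now prove Theorem \ref{thm:n+2}. Let $\pi=\{a,b\}$ be a pair of labels, and let $S$ consist of the other $n+1$. Let $y_i\in\R^{n+1}$ be the vertices of the bipyramid formed by two regular unit simplices with common facet $S$. Thus $|y_a-y_b|=2h$. Let $\E_\pi$ be given by \eqref{eq:E}, and $\I_\pi$ by \eqref{eq:profile} with unrestricted $k$. Each $y_i$ is a vertex of the convex hull, so $\E_\pi$ is $C^1$ and strictly convex modulo constants.

For $\R^n$ we use the limits of these objects. Normalize $y_0=0$ and $k_0=0$. As $t\to0$, the function $t^{-m}\E_\pi(k/t)$ increases to the integral \eqref{eq:E} with density $c|x|^{-2n-1}$. We denote the limit by $\E^0_\pi$. It is finite, $C^1$ and strictly convex on $\{k_1,\dots,k_N>0\}$, and it blows up at the boundary. Let $\I_\pi^0$ be the corresponding profile. By convexity and \eqref{eq:flat}, $(s/2)^m\I_\pi(v(z_s))$ converges to $\I^0_\pi$ of the Euclidean volumes, and the rescaled optimal pressures converge too. Read as a principal value, $\E^0_\pi$ is unchanged when all the $y_i$ are translated.

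\medskip\noindent\emph{Step 1: a lower bound.}
Suppose that cells $a$ and $b$ of $\Omega$ are not adjacent. For $0<\sigma<2h$ there is a non-degenerate simplex with $|y_{ab}|=\sigma$ and all other edges of length one. Apply Proposition \ref{prop:compare} to it, and let $\sigma\to2h$. The profiles converge uniformly, so
\[
D=A-\I_\pi(v)
\]
is a non-negative supersolution. Hence $P(\Omega)\ge\I_\pi$ on $\S^n$, and $P(\Omega)\ge\I_\pi^0$ in $\R^n$. By (M2), equality in either case forces $D\equiv0$.

\medskip\noindent\emph{Step 2: two-point symmetrization.}
Suppose that $k_a<k_i$ for some $i\in S$. We claim that
\begin{equation}\label{eq:polar}
\E_{\{i,b\}}(k)<\E_{\{a,b\}}(k),
\end{equation}
and likewise for $\E^0$. Let $x\mapsto x^*$ be the reflection exchanging $y_a$ and $y_i$, and put the origin on its mirror. Replacing $y_b$ by $y_b^*$ produces the bipyramid for $\{i,b\}$.

Write $\psi_j(x)=y_j\cdot x-k_j$ and $R=\max_{j\ne b}\psi_j$. If $(y_a-y_i)\cdot x>0$, then $R(x)\ge R(x^*)$ because $k_a<k_i$. Also $\psi_b(x)<\psi_b(x^*)$, because $y_b$ is closer to $y_i$ than to $y_a$. Therefore, with $\vee$ denoting the maximum,
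\[
R(x)\vee\psi_b(x)+R(x^*)\vee\psi_b(x^*)\ \ge\ R(x)\vee\psi_b(x^*)+R(x^*)\vee\psi_b(x).
\]
The inequality is strict if $\psi_b(x^*)$ slightly exceeds $\psi_i(x^*)$ and both far exceed the other $\psi_j(x^*)$. Such points form a set with non-empty interior, since $[y_b,y_i]$ is an edge of the bipyramid. Integrating proves \eqref{eq:polar}.

\medskip\noindent\emph{Step 3: the best pair.}
Fix the volumes $v$. Let $\pi=\{a,b\}$ minimize $\I_\pi(v)$, or $\I^0_\pi(v)$ in $\R^n$, and let $k$ be the optimal pressure vector. By \eqref{eq:polar}, $k_a,k_b\ge k_i$ for all $i\in S$. In $\R^n$, this shows that $0\in S$.

Suppose that $v_a>v_i$ for some $i\in S$. Exchange the roles and the pressures of $a$ and $i$. This preserves $\E$, and changes $k\cdot v$ by $(k_a-k_i)(v_i-v_a)\le0$. By minimality, the exchanged vector is optimal for the pair $\{i,b\}$. Its volume vector is therefore $v$, and it is also $v$ with the entries $a$ and $i$ exchanged. This is a contradiction. So $a$ and $b$ are two smallest cells.

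If $k_a+k_b=2\bar k_S$, then $k$ is constant. This is impossible in $\R^n$. On $\S^n$ it would give $v_a=v_b=|\S^n|/(n+2)$, which exceeds the other volumes. Hence $k_a+k_b>2\bar k_S$.

\medskip\noindent\emph{Step 4: the stacked bubble.}
Whenever $k_a+k_b>2\bar k_S$, we have $\psi_a+\psi_b<2\bar\psi_S$ everywhere. So at most one of $\psi_a,\psi_b$ exceeds $\max_S\psi$, and
\[
\E_\pi=\E_{S\cup\{a\}}+\E_{S\cup\{b\}}-\E_S .
\]
By \eqref{eq:ell}, there is a stacked bubble $\Omega^*$ in $\S^n$ with pressures $k$. It has volumes $v$ and perimeter $\I_\pi(v)$.

In $\R^n$, choose the sites of $S\cup\{b\}$ to have Euclidean pressures $k$. For instance, take $Y_i=(y_i,0)$ and $\xi=(\zeta,|\zeta|)$, where $y_{i0}\cdot\zeta=k_i$. The projection of $\xi$ to the plane of $\gamma_S$ is timelike, since $k$ is not constant on $S$. So $Y_a$ can be chosen as before, and $\ell_S>0$. Viewing the resulting bubble $\Omega^*$ from $z_s$ and using \eqref{eq:flat}, we find that it has volumes $v$ and perimeter $\I^0_\pi(v)$.

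Steps 1 and 3 now give $P(\Omega)\ge P(\Omega^*)$. In case of equality, the non-adjacent pair of $\Omega$ is a best pair, and $D\equiv0$. The inequality $k_a+k_b>2\bar k_S$ holds for $k(z)$ near $o$, or near $z_s$ with $s$ large. There $\I_\pi$ is the stacked profile, so $u=0$ by \eqref{eq:LI}. By Lemma \ref{lem:rigid}, $\Omega$ is the stacked bubble with pressures $k$. \qed

\section{Adding a small bubble}

We now prove Theorem \ref{thm:main}. Volume vectors are again $v=(v_1,\dots,v_N)$, and the volume of cell $0$ is not listed. Let $\mathcal U_N$ be the set of $v$ for which every minimizer is a stacked bubble with necks along its stacking. By the Multi-Bubble Theorem, $\mathcal U_{n+1}$ contains all volume vectors. Fix $v\in\mathcal U_N$.

\subsection{Compactness and density estimates}

Minimizers exist and are bounded, and $I$ is continuous; see \cite[Chapter 29]{Maggi}. We need three further facts.

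\begin{enumerate}[(F1)]
\item \emph{Clusters with volumes tending to $v$ and perimeters tending to $I(v)$ subconverge in $L^1$, after isometries, to a minimizer $\Omega^0$.} On $\S^n$ this is $BV$ compactness. In $\R^n$, nucleation \cite[Chapter 29]{Maggi} gives a local limit with volumes $w\ne0$. Cutting along a large sphere gives $I(w)+I(v-w)\le I(v)$. If $w\ne v$, two distant minimizers for $w$ and $v-w$ would form a minimizer for $v$. But the closure of the union of the bubbles of a stacked bubble is connected, by Lemma \ref{lem:structure}.
\item \emph{For clusters $L^1$-close to $\Omega^0$, any small change $\delta v$ of the $N$ volumes is produced by a diffeomorphism within $C|\delta v|$ of the identity in $C^1$.} This is Almgren's volume-fixing lemma \cite[Theorem 29.14]{Maggi}. It follows from the inverse function theorem, and is unaffected by an additional small cell.
\item \emph{$I(w)\ge I(v)-C|w-v|$ for $w$ near $v$.} Apply (F1) and (F2) to minimizers for $w$.
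\end{enumerate}

Let $a=N+1$ be the new label, with desired volume $\eps^n$, and put $\beta=\beta_{n+1}$. Fix a small $\eps_0>0$. Among clusters with $|\Omega_i|=v_i$ for $1\le i\le N$ and $|\Omega_a|\le\eps_0$, minimize
\[
\mathcal F_\eps(\Omega)=P(\Omega)+\frac{\beta_1}\eps\,(\eps^n-|\Omega_a|)_+ .
\]
The cell $\Omega_a$ is allowed to be empty. The one-sided penalty lets it absorb other cells at no cost. Let $\Omega^\eps$ be any minimizer of $\mathcal F_\eps$. We work along an arbitrary sequence $\eps\to0$, passing freely to subsequences.

Take a minimizer for $v$, and insert a cell of volume $\eps^n$ at one of its vertices. This changes the cluster only in a shrinking ball, where the spherical and Euclidean metrics are almost proportional. By Lemma \ref{lem:insert} and (F2),
\begin{equation}\label{eq:upper}
\mathcal F_\eps(\Omega^\eps)\le I(v)+(\beta+o(1))\eps^m .
\end{equation}
On the other hand, merge $\Omega_a^\eps$ into the cell with which it shares most area. By (F3),
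\[
P(\Omega^\eps)\ge I(v)-C|\Omega_a^\eps|+c|\Omega_a^\eps|^{m/n}.
\]
Since $\eps_0$ is small, it follows that $|\Omega^\eps_a|\le C\eps^n$. By (F1) we may assume that $\Omega^\eps\to\Omega^0$ in $L^1$. The limit is a stacked bubble with necks along some stacking $\T$.

We next run the usual infiltration argument (cf.\ \cite[Lemma 30.2]{Maggi}). For a label $i$, let $\mu(t)=|\Omega_i^\eps\cap B_t(x)|$. Give $\Omega_i^\eps\cap B_t(x)$ to the cell with which it shares most area in $B_t(x)$, and restore $v$ by (F2). The diffeomorphism changes $|\Omega_a^\eps|$ by $O(\mu\eps^n)$. So minimality and the isoperimetric inequality give, for almost every small $t$,
\[
c\,\mu^{m/n}\le\mu'+C_i\,\mu,\qquad C_i=C\ \ (i\le N),\qquad C_a=C/\eps .
\]
Thus $\mu(t)\ge ct^n$ for $t\le c/C_i$, whenever $x$ is in the support of $\Omega_i^\eps$. This has two consequences.
\begin{itemize}
\item For $0\le i\le N$, the cell $\Omega_i^\eps$ eventually lies in any given neighborhood of $\overline{\Omega_i^0}$.
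\item The cell $\Omega_a^\eps$ is covered by a bounded number of balls of radius $\eps$. Group these by the limits of their centers. Then $\Omega_a^\eps$ splits into pieces $X_1,\dots,X_L$ shrinking to distinct points $x_1,\dots,x_L$, with $|X_l|/\eps^n\to t_l>0$.
\end{itemize}
In $\R^n$, pieces escaping to infinity are isolated from the other bubbles. We translate them to bounded positions in the exterior, which preserves $\mathcal F_\eps$. The argument below will show that there are none.

\subsection{The new cell sits at one vertex}

Let $J_l$ be the set of cells of $\Omega^0$ whose closures contain $x_l$.

\begin{proposition}\label{prop:lower}
$P(\Omega^\eps)\ge I(v)+\big(\sum_l\beta_{|J_l|}\,t_l^{m/n}-o(1)\big)\eps^m$.
\end{proposition}

\begin{proof}
Form $\Omega'$ by merging each $X_l$ into a cell of $J_l$. Having necks is an open condition, so $\Omega'$ has necks along $\T$ for small $\eps$. Let $v'(z)$ be its volumes seen from $z$. Let $A(z)$ be the perimeter of the \emph{unmerged} cluster $\Omega^\eps$ seen from $z$. Define
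\[
D'=A-\I(v'),\qquad \alpha_l(z)=\int_{X_l}\rho_z^n,\qquad W=\sum_l\beta_{|J_l|}\,\alpha_l^{m/n},
\]
where $\I$ is the stacked profile of $\T$. By Proposition \ref{prop:compare}, $D'$ is a non-negative supersolution. Each $\alpha_l$ is harmonic with $|\nabla\alpha_l|\le n\alpha_l$, so $(\Delta+m)W\ge0$.

Fix $\delta>0$, let $T$ be large, and put $U=\{z:\sum_l\alpha_l(z)<Te^{-nr}\}$. We claim that $D'\ge(1-\delta)W$ on $\partial U$ for small $\eps$. Take points $z=z(\eps)\in\partial U$. They must tend to some $x_l$, since otherwise $\sum\alpha_l=O(\eps^ne^{-nr})$. Write $J=J_l$. Seen from $z$:
\begin{itemize}
\item The other pieces have volume $o(e^{-nr})$, so $\alpha_l=(T+o(1))e^{-nr}$.
\item The old cells outside $J$ have volume at most $Ce^{-nr}$, with $C$ independent of $T$.
\item Each cell $i\in J$ has $e^{nr}v_i(z)\to\infty$, by Fatou's lemma. Indeed, $e^{nr}\rho_z^n$ tends to a multiple of $|x-x_l|^{-2n}$, and $\Omega_i^0$ has positive density at $x_l$.
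\end{itemize}
In $\Omega^\eps$, merge the other pieces as in $\Omega'$, and then merge all old cells outside $J$ into one cell of $J$. This does not increase the perimeter. Let $\tilde v$ be the volumes of the resulting cluster seen from $z$, and let $\bar v$ be those obtained by merging $X_l$ as well. The Multi-Bubble Theorem gives $A(z)\ge\I_{J\cup\{a\}}(\tilde v)$. Lemma \ref{lem:merge} gives $\I(v'(z))\le\I_J(\bar v)+Ce^{-mr}$. By Lemma \ref{lem:insert},
\[
D'(z)\ge\big(\beta_{|J|}-o(1)-CT^{-m/n}\big)\,\alpha_l^{m/n}.
\]
This proves the claim if $T$ is large.

On $U$ we have $W=O(e^{-mr})=o(\phi)$. So (M1) gives $D'\ge(1-\delta)W$ throughout $U$. Evaluate this at $o$ in the spherical case. In the Euclidean case evaluate at $z_s$, let $s\to\infty$, and use \eqref{eq:flat} and \eqref{eq:liminf}. These points lie in $U$ for small $\eps$. We obtain
\[
P(\Omega^\eps)\ge I(w)+(1-\delta)\sum_l\beta_{|J_l|}|X_l|^{m/n},
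\]
where $w$ is the volume vector of $\Omega'$. Since $|w-v|=O(\eps^n)$, (F3) finishes the proof.
\end{proof}

\subsection{Conclusion of the proof}

Combining \eqref{eq:upper} with Proposition \ref{prop:lower} gives
\[
\sum_l\beta_{|J_l|}\,t_l^{m/n}+\beta_1\Big(1-\sum_lt_l\Big)_+\le\beta .
\]
Recall that $\beta_j>\beta$ for $j\le n$, and that $t^{m/n}$ is strictly subadditive. Hence $L=1$, $t_1=1$ and $|J_1|=n+1$. So the entire new cell shrinks to a vertex $x_1$ of $\Omega^0$, and $S=J_1$ is a free facet. Let $\T'$ be obtained from $\T$ by adding the simplex $S\cup\{a\}$.

We check that $\Omega^\eps$ has necks along $\T'$. Let $S'$ be an old separator. Then $S$ contains a label outside $S'$, on the same side of $S'$ as $a$. So $x_1$ lies in the cap for that side, and the old neck persists. For $S$ itself, dilate about $x_1$ by a large fixed factor. This moves the old cells outside $S$ into a small cap about the antipode. It also makes the volumes of the cells in $S$ almost equal, since $\Omega^0$ is asymptotic to the regular simplicial cone at $x_1$. For small $\eps$, the new cell lies in the cap about $x_1$.

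The cluster $\Omega^\eps$ is a minimizer for its own volumes. By Theorem \ref{thm:necks}, it is a stacked bubble of type $\T'$.

It remains to see that $|\Omega_a^\eps|=\eps^n$ exactly. Normalize the pressures in $\M^n$ by $k_0=0$. Changing only the volume of cell $a$ changes the perimeter at the rate $mk_a$. So if $|\Omega^\eps_a|\ne\eps^n$, minimality of $\mathcal F_\eps$ forces $mk_a=0$ or $mk_a=\beta_1/\eps$.

The old sites and pressures stay bounded, by \eqref{eq:cap}. Using \eqref{eq:cap} again,
\[
mk_a\le(mb_n^{1/n}+o(1))/\eps<\beta_1/\eps .
\]
Since cell $a$ shrinks to $x_1$, its neck length tends to infinity. Then $\nu_a$ is asymptotic to a large past-pointing null vector over $x_1$. As $x_1\ne\infty$ in the Euclidean case, $k_a\to+\infty$. Both values are thus excluded.

Therefore $\min\mathcal F_\eps=I(v,\eps^n)$ for small $\eps$, and every minimizer with volumes $(v,\eps^n)$ minimizes $\mathcal F_\eps$. The sequence and the minimizers $\Omega^\eps$ were arbitrary, so $(v,\eps^n)\in\mathcal U_{N+1}$ for all small $\eps$.

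Finally, $\mathcal U_N$ is open. Indeed, minimizers for volumes tending to $v$ subconverge by (F1). They have necks by the same density estimates, and so are stacked by Theorem \ref{thm:necks}. This proves Theorem \ref{thm:main}. \qed

\section{Concluding remarks}

\subsection{What remains open}

The thresholds in Theorem \ref{thm:main} come from compactness, and are not explicit. Theorem \ref{thm:n+2} does not settle the $(n+2)$-bubble problem for all volumes. It reduces that problem to the following.

\begin{question}
Can the $n+3$ cells of a minimizing $(n+2)$-bubble cluster be pairwise adjacent?
\end{question}

\subsection{Which minimizers are spherical?}

A parameter count suggests that stacked bubbles are the only spherical family available for open sets of volumes. With $q$ cells, the sites have $(n+2)(q-1)-\binom{n+1}2$ parameters modulo isometries. Each interface imposes one equation, and the volumes impose $q-1$ more. This leaves room for $(n+1)q-\binom{n+2}2$ interfaces. By the Lower Bound Theorem \cite{Barnette,Kalai}, this is the least number of edges of a triangulated $n$-sphere with $q$ vertices, and for $n\ge3$ it is attained only by stacked spheres. The count is not a proof, since the equations may be dependent.

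\begin{question}
Let $n\ge3$ and $N\ge n+2$. For almost every volume vector, is every spherical Voronoi minimizer of stacked combinatorial type?
\end{question}

\begin{thebibliography}{99}
\bibitem{Barnette} D.~Barnette, \emph{A proof of the lower bound conjecture for convex polytopes}, Pacific J. Math. 46 (1973), 349--354.
\bibitem{Borell} C.~Borell, \emph{Convex set functions in $d$-space}, Period. Math. Hungar. 6 (1975), 111--136.
\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Prékopa--Leindler theorems}, J. Funct. Anal. 22 (1976), 366--389.
\bibitem{Hales} T.~C.~Hales, \emph{The honeycomb problem on the sphere}, arXiv:math/0211234.
\bibitem{HMRR} M.~Hutchings, F.~Morgan, M.~Ritoré and A.~Ros, \emph{Proof of the double bubble conjecture}, Ann. of Math. 155 (2002), 459--489.
\bibitem{Kalai} G.~Kalai, \emph{Rigidity and the lower bound theorem I}, Invent. Math. 88 (1987), 125--151.
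\bibitem{LG} C.~Lu, G.~Wang, G.~Wang, C.~Xia and X.~Zhang, \emph{Lévy--Gromov isoperimetric inequalities for clusters}, arXiv:2612.38858.
\bibitem{Maggi} F.~Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
\bibitem{MN-structure} E.~Milman and J.~Neeman, \emph{The structure of isoperimetric bubbles on $\R^n$ and $\S^n$}, arXiv:2205.09102.
\bibitem{MN-Plateau} E.~Milman and J.~Neeman, \emph{Plateau bubbles and the quintuple bubble theorem on $\S^n$}, arXiv:2307.08164.
\bibitem{PT} E.~Paolini and V.~M.~Tortorelli, \emph{The quadruple planar bubble enclosing equal areas is symmetric}, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem{Prekopa} A.~Prékopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973), 335--343.
\bibitem{SM} J.~M.~Sullivan and F.~Morgan, \emph{Open problems in soap bubble geometry}, Internat. J. Math. 7 (1996), 833--842.
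\bibitem{Wang0} Z.~Wang, \emph{Noncritical multi-bubbles and hyperbolic double bubbles}, arXiv:2611.00252.
\bibitem{Wang} Z.~Wang, \emph{Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue}, arXiv:2612.10723.
\bibitem{WH} D.~Weaire and S.~Hutzler, \emph{The Physics of Foams}, Oxford University Press, 1999.
\bibitem{Crit1} \emph{Spherical and Euclidean multi-bubble problems: critical case}, arXiv:2612.11573.
\bibitem{Crit2} \emph{The critical case of the spherical and Euclidean multi-bubble inequalities}, arXiv:2612.13811.
\end{thebibliography}

\end{document}
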